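\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Sh}{\mathcal{S}}
\newcommand{\sh}{\mathsf{s}}
\newcommand{\tZ}{\widetilde{Z}}
\newcommand{\tV}{\widetilde{V}}
\newcommand{\avg}{\sideset{}{^*}\sum}
\newcommand{\step}[1]{\medskip\par\noindent\textit{#1}\par\medskip}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\conf}{conf}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\renewcommand{\labelenumi}{(\roman{enumi})}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}

\begin{document}

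\title{Spaces of circle patterns are K\"ahler}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Circle patterns on hyperbolic surfaces are rigid. By the
Koebe--Andreev--Thurston theorem and its extensions (see \cite{BS}), the
combinatorics and the intersection angles determine both the circles and
the surface. Kojima, Mizushima and Tan \cite{KMT} found that moduli appear
when the surface is only required to have a complex projective structure.

Let $S$ be a closed oriented surface of genus $g\geq2$, triangulated with
vertex set $V$, and assign an angle $\Theta_e\in[0,\pi)$ to each edge. We
write $P(\Theta)$ for the space of Delaunay circle patterns with these
intersection angles on projective surfaces marked by $S$; the definition
is recalled in Section \ref{sec:crossratios}. The circle packings with a
given nerve form one such space \cite[Sec.~2]{SY}. A pattern has a
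holonomy representation and an underlying conformal structure. Regarding
its circles as boundaries of planes in hyperbolic $3$-space, it also
gives an ideal polyhedral surface, whose induced metric has a cusp at each
point of $V$. Thus we have maps to Teichm\"uller spaces
\[
\conf:P(\Theta)\to\T(S),\qquad \iota:P(\Theta)\to\T(S\setminus V),
\]
of which the second is an embedding.

Kojima, Mizushima and Tan conjectured that $\conf$ is a homeomorphism for
packings. Schlenker and Yarmola proved that it is proper \cite{SY}, and
Bonsante and Wolf proved that spaces of packings are smooth and that a
packing cannot be deformed within a fixed projective surface \cite{BW}.
The symplectic geometry of $P(\Theta)$ was taken up by Lam \cite{Lam}. Let
$\omega$ be the restriction by $\iota$ of the Weil--Petersson form. Lam
showed that $\omega$ agrees, up to a constant, with the pullback of
Goldman's form from the $\mathrm{PSL}_2\C$-character variety, and he
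conjectured that it is nondegenerate. He has also studied the corresponding
question for tori \cite{LamTori}.

We prove Lam's conjecture, in a stronger form:

\begin{bigthm}\label{thm:main}
Spaces of circle patterns are K\"ahler. More precisely, if $g\geq2$ and
$P(\Theta)$ is nonempty, then:
\begin{enumerate}
\item $P(\Theta)$ is a real-analytic manifold of dimension $6g-6$ on which
$\omega$ is everywhere nondegenerate.
\item The map $\conf$ is a local diffeomorphism, and $\omega$ is a
K\"ahler form for the complex structure pulled back from $\T(S)$.
\end{enumerate}
\end{bigthm}

Nondegeneracy of $\omega$ cannot be read off from the map $\conf$. For
example, a Bers slice is a family of projective structures that maps
diffeomorphically onto $\T(S)$, and Goldman's form vanishes identically on
it. We make no claims here about the global behavior of $\conf$.

\subsection*{The positivity problem}
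A circle pattern is described by one complex cross ratio for each edge. If
the vertices move and the angles are allowed to change, the logarithmic
derivatives of the cross ratios form a vector $q$ in the complexified
tangent space of $\T(S\setminus V)$. This space carries the indefinite
Hermitian form
\[ h(q)=i\,\omega(\bar q,q). \]
Theorem \ref{thm:main} follows by linear algebra once the sign of $h$ is
known on two kinds of deformations. Call a vector field on the universal
cover of a projective surface \emph{automorphic} if deck transformations
change it only by M\"obius vector fields.

\begin{bigthm}[Positivity Theorem]\label{thm:positivity}
At any point of $P(\Theta)$:
\begin{enumerate}
\item If the vertices move on the fixed projective surface, with
velocities that are not all zero, then $h>0$.
\item If the vertices move along a holomorphic automorphic vector field
that is not M\"obius, then $h<0$. The form $\omega$ vanishes on any pair
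of such deformations.
\end{enumerate}
\end{bigthm}

For configurations in the sphere, the form in (i) is the K\"ahler form of
David and Eynard \cite{DE}, \cite{CDE}. It is positive modulo M\"obius
fields because the convex hull of the points can be cut into ideal
tetrahedra. Decompositions of this kind are also behind Schlenker's
rigidity theorem for hyperbolic manifolds with ideal polyhedral boundary
\cite{Sch}. In our setting the polyhedral surface is only locally convex
and the holonomy need not be discrete, so there is no convex hull to cut
up. Most of the paper is spent finding a substitute.

\subsection*{Steps to the positivity theorem}
Our method comes from Dumas's proof that skinning maps are finite-to-one
\cite{Dum}. Dumas writes the Thurston symplectic form as a sum of
\emph{triangle forms}. By cancellation along interior faces he turns it
into a sum of \emph{tetrahedron forms}, each of which can be evaluated
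from a configuration of four points. He then plays the result against the
definiteness of the form on the space of holomorphic quadratic
differentials. We use both ideas, with points of $\CP^1$ in place of his
points of a tree.

\step{Step 1. The tetrahedron form has a sign.}
For four points moving in $\CP^1$, the bilinear tetrahedron form vanishes,
and its Hermitian version is nonnegative if one point lies inside the
circle through the other three (Lemma \ref{lem:tetrahedron}). This sign is
familiar from the work of Neumann--Zagier \cite{NZ} and Choi \cite{Choi}
on ideal triangulations.

\step{Step 2. Cancellation without a $3$-manifold.}
We use all triples of vertices that lie on the boundary of a round disk in
the universal cover. Let $A_k$ be the sum of the Hermitian triangle forms
over the orbits of such triples with $k$ vertices inside the disk, so that
$A_0=h$. Let $H_k\geq0$ be the sum of the tetrahedron forms obtained by
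joining these triples to their interior vertices. In general position,
cancellation along pencils of circles gives
\begin{equation}\label{eqn:master}
A_0=\sum_{j=1}^k\frac{H_j}{j\binom{j+3}{3}}
+\frac{A_0+\dots+A_k}{\binom{k+3}{3}}.
\end{equation}
The coefficients are those that occur in the analysis by Clarkson and Shor
\cite{CS} of a Delaunay triangulation built in random order.

\step{Step 3. The remainder tends to zero.}
When the projective structure is fixed, we rewrite $A_k$ as an integral
over the circles of directions at the vertices and obtain $A_k=O(k)$. The
last term of \eqref{eqn:master} is then $O(1/k)$, which leads to part (i)
of Theorem \ref{thm:positivity}.

\step{Step 4. Refinement.}
The same cancellation shows that $h$ increases when vertices are added.
For a holomorphic vector field, $h$ tends to zero as the vertices become
dense. This gives part (ii).

\subsection*{Applications and complements}
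The proof shows that the holonomy map is a totally real immersion of
$P(\Theta)$ (Corollary \ref{cor:real}). It also gives a minimax formula
for the K\"ahler metric, from which one sees that the metric increases
under refinement of the pattern (Corollary \ref{cor:minimax}). A dual
result holds when the induced metric of the polyhedral surface is fixed
instead of its angles (Corollary \ref{cor:dual}); those spaces were
recently studied by Lam and Lutz \cite{LL}. The smoothness and rigidity
results of \cite{BW} and \cite{Lam} are not used in our arguments.

\subsection*{Structure of the paper}
Section \ref{sec:prelim} fixes notation. Section \ref{sec:nets} isolates
the one global property of the vertex set that we need, and Section
\ref{sec:forms} sets up the cancellation. The two parts of Theorem
\ref{thm:positivity} are proved in Sections \ref{sec:moving} and
\ref{sec:holomorphic}. Section \ref{sec:kahler} contains the proofs of
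Theorem \ref{thm:main} and the corollaries.

\section{Preliminaries}\label{sec:prelim}

\subsection{Projective structures}\label{sec:projective}
Let $\Gamma=\pi_1S$. A projective structure $Z$ on $S$ has a developing
map $\dev:\tZ\to\CP^1$, which is a local biholomorphism equivariant under
the holonomy $\Gamma\to\mathrm{PSL}_2\C$. Marked projective structures
form a complex manifold of dimension $6g-6$. Its projection to $\T(S)$ is
a holomorphic submersion, whose fibers are parameterized by holomorphic
quadratic differentials through the Schwarzian derivative. By the theorem
of Hejhal, Earle and Hubbard, its holonomy map to the character variety is
a local biholomorphism. See \cite{Survey} for these facts.

Distances in $\tZ$ are measured in the conformal hyperbolic metric. In
formulas, a point of $\tZ$ stands for its developed image in some affine
coordinate. A \emph{M\"obius field} on $\tZ$ is the pullback of a
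holomorphic vector field on $\CP^1$. There is exactly one with given
values at three points with distinct developed images. A smooth vector
field $v$ on $\tZ$ is \emph{automorphic} if $\gamma^*v-v$ is a M\"obius
field for all $\gamma\in\Gamma$, and \emph{invariant} if $\gamma^*v=v$.

\subsection{Round disks}\label{sec:disks}
A \emph{round disk} is a subset of $\tZ$ that develops homeomorphically
onto a closed round disk in $\CP^1$. Equivalently, it is the image of a
continuous section of $\dev$ over such a disk.

\begin{lem}\label{lem:disks}\mbox{}
\begin{enumerate}
\item If round disks $D,D'$ meet, then $\dev$ is injective on $D\cup D'$
and $\dev(D\cup D')\neq\CP^1$.
\item The map $\dev$ is injective on a neighborhood of any round disk $D$.
Thus disks close to $\dev(D)$ lift to round disks close to $D$.
\item A sequence of round disks in a compact subset of $\tZ$ has a
subsequence converging to a round disk or to a point.
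\end{enumerate}
\end{lem}

\begin{proof}
There is no section of $\dev$ over all of $\CP^1$, since its image would
be open and compact. The intersection of two closed round disks in $\CP^1$
is connected, so sections over them that agree at one point combine to a
section over the union. This proves (i). Part (ii) holds for any local
homeomorphism that is injective on a compact set. In (iii) the sections
are uniformly Lipschitz for the spherical metric. A subsequence of their
graphs therefore converges to the graph of a section over a point, a disk,
or $\CP^1$, and the last case has been excluded.
\end{proof}

By (i), a round disk is determined by three boundary points, and round
disks with a common boundary point and the same inward normal there are
nested.

The round disks whose boundaries contain two given points $x,y$ form a
\emph{pencil}. If the pencil is nonempty, choose a coordinate with $x=0$
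and $y=\infty$, and let $D_\phi$ be the member over the half-plane
$\{\re(e^{-i\phi}\zeta)\geq0\}$, when there is one. By Lemma
\ref{lem:disks}, the parameters $\phi$ that occur form an open subset of
the circle containing no antipodal pair, and those with
$\diam D_\phi\leq\ell$ form a compact set for each $\ell$. The normals at
$x$ and $y$ rotate at unit speed in $\phi$. As $\phi$ increases, a third
boundary point $u$ enters the disk if $(x,y,u)$ is positively ordered on
the boundary, and leaves it otherwise.

\subsection{Cross ratios}\label{sec:crossratios}
Let $\Delta$ be a triangulation of $S$ with vertex set $V$ and edge set
$E$. Loops and multiple edges are allowed. Put $n=|V|$, so
$|E|=6g-6+3n$. Throughout, $\Theta:E\to[0,\pi)$ has sum $2\pi$ around each
vertex, and the edges with $\Theta_e>0$ cut $S$ into disks, the
\emph{faces} of the pattern. Further inequalities decide whether patterns
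with these angles exist \cite{BS}, \cite{SY}, but we will not need them.

Given positions in $\CP^1$ for the vertices of two adjacent positively
oriented triangles $(x,y,u)$ and $(y,x,u')$, the cross ratio of their
common edge is
\begin{equation}\label{eqn:crossratio}
X_{xy}=-\frac{(u-x)(u'-y)}{(u'-x)(u-y)}.
\end{equation}
Suppose $x=\infty$ has neighbors $y_1,\dots,y_d$, listed clockwise on the
surface. Then the edge $xy_j$ has cross ratio
$X_j=(y_{j+1}-y_j)/(y_j-y_{j-1})$, and the polygon $y_1,\dots,y_d$ closes
up exactly when
\begin{equation}\label{eqn:vertex}
X_1\cdots X_d=1,\qquad \sum_{j=1}^dX_1\cdots X_j=0.
\end{equation}
As in \cite{Lam}, we define $P(\Theta)$ to be the set of $X\in(\C^*)^E$
that satisfy \eqref{eqn:vertex} at every vertex and have
$\arg X_e=\Theta_e$. Such an $X$ determines an equivariant map from the
lifted vertex set $\tV$ to $\CP^1$, up to M\"obius transformations. The
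associated projective structure is described in Section
\ref{sec:pattern}.

\subsection{The Weil--Petersson form}\label{sec:wp}
Let $\sigma=(x,y,u)$ be an oriented triangle and let $a,b$ be complex
weights on its edges. Write $[\alpha,\beta]=\im(\bar\alpha\beta)$. The
triangle form and its Hermitian version are
\begin{align*}
\omega_\sigma(a,b)&=-\frac12\sum_{\mathrm{cyc}}
(a_{xy}b_{yu}-a_{yu}b_{xy}),\\
h_\sigma(a)&=i\,\omega_\sigma(\bar a,a)=\sum_{\mathrm{cyc}}[a_{xy},a_{yu}],
\end{align*}
with sums over cyclic permutations of $x,y,u$. Both change sign with the
orientation, and neither changes when a constant is added to a weight.
Note that $h_\sigma(a)$ is twice the signed area of the Euclidean triangle
with vertices $a_{xy},a_{yu},a_{ux}$.

Summing over the triangles of $\Delta$ gives forms $\omega$ and $h$ on
$\C^E$. In the notation of \eqref{eqn:crossratio}, define
$(\sh a)_{xy}=a_{xu}+a_{yu'}-a_{xu'}-a_{yu}$. Collecting terms gives
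\begin{equation}\label{eqn:pairing}
\omega(a,b)=-\frac12\sum_{e\in E}(\sh a)_e\,b_e.
\end{equation}
On each triangle one can write $a_{xy}=r_x+r_y$ in a unique way, and
$\sh a=0$ says that the numbers $r_x$ agree on adjacent triangles. Thus
$\ker\sh\cong\C^V$. As $\sh$ is skew-symmetric, its image is the space
$\Sh$ of weights with sum zero around every vertex, and $\omega$ descends
to a nondegenerate form on $\Sh$. We have $\dim_\C\Sh=6g-6+2n$.

Shear coordinates identify the set of real points $\Sh_\R$ with
$\T(S\setminus V)$, and $\iota(X)=\log|X|$. By Penner's formula \cite{Pen},
the form $\omega$ on $\Sh_\R$ is a constant multiple of the
Weil--Petersson form. We take it as our normalization of that form.

\section{Nets}\label{sec:nets}

\subsection{Nets and their perturbations}
Let $W\subset\tZ$ be a nonempty union of finitely many orbits of a
finite-index subgroup $\Gamma'\subset\Gamma$. For a round disk $D$, let
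$I(D)$ be the set of points of $W$ in its interior, and call $D$
\emph{empty} if $I(D)=\emptyset$. We say that $W$ is a \emph{net} if the
diameters of empty disks are bounded. A \emph{cell} of $W$ is an empty
disk with at least three points of $W$ on its boundary. A net has finitely
many $\Gamma'$-orbits of cells.

\begin{lem}\label{lem:diameter}
If empty disks have diameter at most $R$, then a round disk with
$|I(D)|\leq k$, where $k\geq1$, has diameter at most $2kR$.
\end{lem}

\begin{proof}
We may assume $I(D)\neq\emptyset$. Let $p\notin W$ be an interior point of
$D$. In the Poincar\'e metric of $D$, the disk centered at $p$ that passes
through the nearest point of $I(D)$ is an empty round disk. Hence the
interior of $D$, which is connected, is covered by at most $k$ closed
balls of radius $R$.
\end{proof}

For a $\Gamma$-invariant net $W$, we write $W_\nu\to W$ if the sets $W_\nu$
are obtained by moving the points of $W$, equivariantly for one
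finite-index subgroup $\Gamma'$, through distances tending to zero. We
call a set \emph{generic at scale $\ell$} if no round disk of diameter at
most $\ell$ has four of its points on the boundary.

\begin{lem}\label{lem:perturb}
Let $W$ be a $\Gamma$-invariant net whose empty disks have diameter at
most $R$.
\begin{enumerate}
\item If $W_\nu\to W$, then for large $\nu$ the empty disks of $W_\nu$
have diameter at most $R+1$.
\item For every $\ell$ there is a sequence $W_\nu\to W$ whose members are
generic at scale $\ell$.
\end{enumerate}
\end{lem}

\begin{proof}
If (i) fails, then after shrinking we have empty disks of diameter exactly
$R+1$ for infinitely many $\nu$. Translate them by $\Gamma$ into a compact
set. By Lemma \ref{lem:disks} a subsequence converges to a round disk of
that diameter which is empty for $W$, a contradiction.

For (ii), residual finiteness gives a subgroup $\Gamma'$ whose nontrivial
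elements move every point by more than $\ell+2$. Move the
$\Gamma'$-orbits in $W$ independently, by less than $1$. Only quadruples
of diameter at most $\ell+2$ can lead to a failure of genericity. There
are finitely many modulo $\Gamma'$, and each involves four different
orbits. Thus almost every displacement is generic.
\end{proof}

\subsection{The vertices of a circle pattern}\label{sec:pattern}
Let $X\in P(\Theta)$. We recall how its projective structure is built; the
decomposition that appears is that of Thurston and Kulkarni--Pinkall
\cite{KP}.

The cross ratios of the diagonals of a face $F$ are positive, so its
vertices map to distinct points in positive order on the boundary of a
disk $D_F\subset\CP^1$. Let $Q_F$ be the ideal polygon they span in the
Poincar\'e metric of $D_F$, vertices included. If faces $F,F'$ are adjacent
along $e$, the corresponding sides of $Q_F$ and $Q_{F'}$ bound a lune
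$L_e$ of angle $\Theta_e$. Glue the polygons and lunes along their sides.
If a vertex is placed at $\infty$, its neighbors form a convex polygon, by
\eqref{eqn:vertex} and the condition on the angle sum. Near $\infty$ the
pieces are the perpendicular half-strips on the sides of this polygon and
the sectors between them, which tile a neighborhood of $\infty$. The
gluing therefore gives a projective structure $Z$ on $S$, with
$\tV\subset\tZ$.

\begin{prop}\label{prop:net}
The set $\tV$ is a net. Its cells correspond bijectively to the lifted
faces $F$, and the points of $\tV$ in the cell of $F$ are exactly the
vertices of $F$.
\end{prop}

\begin{proof}
We first lift $D_F$. For a side $e$ of $Q_F$ and $0<\alpha\leq\pi/2$, let
$B(F,e,\alpha)\subset\CP^1$ be the closed lune of angle $\alpha$ attached
to the outside of $Q_F$ along $e$. We claim that the section over this
side extends to the lune, and that its image meets $\tV$ only at the two
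tips.

Let $\theta$ be the least positive value of $\Theta$, and use induction on
$\lceil\alpha/\theta\rceil$. If $\alpha\leq\Theta_e$, the lune lies in
$L_e$. Otherwise it is the union of $L_e$ and a lune $B'\subset D_{F'}$ of
angle $\alpha'=\alpha-\Theta_e<\pi/2$. In the Poincar\'e metric of
$D_{F'}$, the lune $B'$ is a one-sided neighborhood of the side $e$ of
$Q_{F'}$. A point of $B'$ beyond another side $e'$ is closer to $e'$ than
to $e$, so
\[ B'\subset Q_{F'}\cup\bigcup_{e'\neq e}B(F',e',\alpha'). \]
The sets on the right meet only in sides and vertices of $Q_{F'}$, so by
induction there is a section over their union. Since $B'$ meets
$\partial D_{F'}$ only at its tips, the claim follows. Taking
$\alpha=\pi/2$ on every side lifts $D_F$ to a round disk that contains
$Q_F$ and meets $\tV$ only in the vertices of $F$. We denote it by $D_F$
again.

For adjacent faces, the disks between $D_F$ and $D_{F'}$ in their common
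pencil lie in $D_F\cup D_{F'}$. They are empty and have just two points of
$\tV$ on the boundary. Call these disks and the $D_F$ \emph{pattern
disks}. They have bounded diameter, and their interiors cover
$\tZ\setminus\tV$. It suffices to show that every empty disk $D$ lies in a
pattern disk, since a proper round subdisk touches the boundary of a disk
in at most one point.

Among the pattern disks meeting $D$, choose $D'$ to maximize the inversive
product with $D$. This product is the cosine of the angle between the
inward normals when the boundaries cross, and it is at least $1$ when the
disks are nested. By Lemma \ref{lem:disks}(i) the maximum exceeds $-1$. We
cannot have $D'\subsetneq D$, since $D$ is empty and $D'$ contains two
vertices. So if $D\not\subset D'$, the boundaries cross. The open arc of
$\partial D'$ inside $D$ then lies between two consecutive vertices on
$\partial D'$. Normalize so that these are $0$ and $\infty$, the disk $D'$
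is the upper half-plane, and the arc is in the positive real axis. Now $D$
is a Euclidean disk whose center has positive real part, or a half-plane
whose inward normal has positive real part. Turning the normal of $D'$
slightly from $i$ toward $1$ gives a pattern disk with larger inversive
product, a contradiction.
\end{proof}

\section{Triangle and tetrahedron forms}\label{sec:forms}

\subsection{Weights from vector fields}
Let $v$ be a smooth vector field on $\tZ$, written as a complex function
in a projective coordinate $\zeta$, and put $v'=\partial v/\partial\zeta$.
For points with distinct developed images define
\begin{equation}\label{eqn:weights}
p_x(y)=\frac{v(x)}{x-y}-\frac{v'(x)}2,\qquad
a^v_{xy}=p_x(y)+p_y(x).
\end{equation}
A M\"obius transformation $M$ satisfies
$(Mx-My)^2=M'(x)M'(y)(x-y)^2$, and the logarithmic derivative of this
identity shows that $p_x(y)$ does not depend on the coordinate. The weight
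$a^v$ vanishes if $v$ is a M\"obius field, so it is $\Gamma$-invariant if
$v$ is automorphic. We abbreviate $h_\sigma(v)=h_\sigma(a^v)$ and
$\omega_\sigma(v,w)=\omega_\sigma(a^v,a^w)$.

If the vertices of a pattern move with velocities given by an automorphic
field $v$, the logarithmic derivative of \eqref{eqn:crossratio} is
\[ q_v:=\sh a^v\in\Sh. \]
It depends only on the values of $v$ at the vertices.

\subsection{The sign of a tetrahedron}
For an alternating function $c$ of three points and $\sigma=(x,y,u)$, put
\[ \delta c(\sigma,z)=c(z,x,y)+c(z,y,u)+c(z,u,x)-c(x,y,u). \]

\begin{lem}\label{lem:tetrahedron}
Let $\sigma=(x,y,u)$ be positively ordered on the boundary of a round disk
$D$, and let $z$ be a fourth point of $D$. For any smooth vector fields
$v,w$, the functions $\omega=\omega_\bullet(v,w)$ and $h=h_\bullet(v)$
satisfy:
\begin{enumerate}
\item $\delta\omega(\sigma,z)=0$.
\item If $z\in\partial D$, then $\delta h(\sigma,z)=0$.
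\item If $z\notin\partial D$, then $\delta h(\sigma,z)\geq0$, with equality
exactly when $v$ agrees with a M\"obius field at all four points.
\end{enumerate}
\end{lem}

\begin{proof}
Given a weight $a$ on the six edges, add the weights of opposite edges to
obtain a weight on $\sigma$:
\[ \hat a=(a_{xy}+a_{uz},\ a_{yu}+a_{xz},\ a_{ux}+a_{yz}). \]
Expanding both sides shows that
$\delta\omega(\sigma,z)=-\omega_\sigma(\hat a^v,\hat a^w)$ and
$\delta h(\sigma,z)=-h_\sigma(\hat a^v)$. This is the tetrahedron identity
of \cite[Sec.~3.4]{Dum}. Take $D$ to be the unit disk and subtract a
M\"obius field so that $v$ vanishes at $x,y,u$. Modulo a constant weight,
\[
\hat a^v=v(z)\,b,\qquad
b=\Bigl(\frac1{z-u},\frac1{z-x},\frac1{z-y}\Bigr).
\]
Likewise $\hat a^w$ is a multiple of $b$ modulo a constant, which gives
(i). If $z\in\partial D$, the entries of $b$ are collinear, which gives
(ii). Otherwise we can take $z=0$. Then $b=-(\bar u,\bar x,\bar y)$ is a
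clockwise triangle, so $h_\sigma(b)<0$, and (iii) follows.
\end{proof}

\subsection{The forms of a net}
For a $\Gamma'$-invariant collection, $\sum^*$ denotes the sum over its
$\Gamma'$-orbits divided by $[\Gamma:\Gamma']$. Since $\Gamma$ is
torsion-free, it acts freely on nonempty finite subsets of $\tZ$.

Let $W$ be a net and let $v,w$ be automorphic. The points of $W$ on the
boundary of a cell form an oriented polygon. Triangulate these polygons
equivariantly by diagonals, and define
\[
h_W(v)=\avg_\sigma h_\sigma(v),\qquad
\omega_W(v,w)=\avg_\sigma\omega_\sigma(v,w).
\]
By Lemma \ref{lem:tetrahedron} these sums are unchanged by flipping a
diagonal, so they do not depend on the triangulation. For a circle pattern,
Proposition \ref{prop:net} gives
\begin{equation}\label{eqn:pattern}
h_{\tV}(v)=h(q_v),\qquad \omega_{\tV}(v,w)=\omega(q_v,q_w).
\end{equation}

\begin{lem}\label{lem:continuity}
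If $W_\nu\to W$, then for large $\nu$ the polygons of $W_\nu$ are obtained
by subdividing those of $W$ along diagonals. Consequently
$h_{W_\nu}(v)\to h_W(v)$ and $\omega_{W_\nu}(v,w)\to\omega_W(v,w)$.
\end{lem}

\begin{proof}
By Lemmas \ref{lem:disks} and \ref{lem:perturb}, for large $\nu$ each cell
of $W_\nu$ is close to a cell $D$ of $W$. Take $D$ to be the unit disk. The
displaced points of $W\cap\partial D$ are in convex position. Any three of
them lie on the boundary of a round disk close to $D$, and that disk
misses the rest of $W_\nu$. The cells of $W_\nu$ near $D$ are thus the cells
of the Euclidean Delaunay decomposition of this finite set, and they
subdivide its convex hull.
\end{proof}

\subsection{Cancellation along pencils}
A \emph{triangle} of $W$ is a triple $\sigma=(x,y,u)$ of points of $W$, up
to cyclic permutation, that is positively ordered on the boundary of a
round disk $D_\sigma$. The disk need not be empty. We write
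$I_\sigma=I(D_\sigma)$.

\begin{lem}\label{lem:cancel}
Let $W$ be generic at scale $\ell$. Let $\Phi(x,y,I)$ be a
$\Gamma'$-invariant function of two points of $W$ and a finite set of
further points of $W$, all lying in one round disk. Suppose that $\Phi$ is
antisymmetric in $x,y$, and that $\Phi(x,y,I(D))=0$ whenever
$x,y\in\partial D$ and $\diam D>\ell$. Then
\[
\avg_{\sigma}\ \sum_{\mathrm{cyc}}
\bigl(\Phi(x,y,I_\sigma\cup\{u\})-\Phi(x,y,I_\sigma)\bigr)=0,
\]
where $\sigma=(x,y,u)$ runs over triangles with $\diam D_\sigma\leq\ell$.
\end{lem}

\begin{proof}
Fix $x,y$ and consider $\phi\mapsto\Phi(x,y,I(D_\phi))$ on their pencil,
extended by zero to the whole circle. By Section \ref{sec:disks} this is a
step function. Its jumps occur where a single point $u$ enters the disk,
at a triangle $(x,y,u)$, or leaves it, at a triangle $(y,x,u)$. By
antisymmetry, the jump in either case is the term of the displayed sum
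belonging to that triangle and the edge $\{x,y\}$. The jumps of a step
function on a circle add up to zero. Now sum over the orbits of unordered
pairs.
\end{proof}

\section{Positivity: Moving the vertices}\label{sec:moving}

By \eqref{eqn:pattern}, Theorem \ref{thm:positivity}(i) is a special case
of the following statement, which is the goal of this section.

\begin{thm}\label{thm:moving}
Let $W$ be a $\Gamma$-invariant net and $v$ an invariant vector field.
Then $h_W(v)\geq0$, with equality only if $v$ vanishes on $W$.
\end{thm}

Let $R$ bound the diameters of the empty disks of $W$. Fix $k\geq1$, and
choose $W_\nu\to W$ generic at scale $\ell=2k(R+1)$. By Lemmas
\ref{lem:diameter} and \ref{lem:perturb}, for large $\nu$ every disk with
at most $k$ interior points of $W_\nu$ has diameter at most $\ell$. For
such $\nu$ and $0\leq j\leq k$, define the following finite sums over
triangles of $W_\nu$:
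\[
A_j=\avg_{|I_\sigma|=j}h_\sigma(v),\qquad
H_j=\avg_{|I_\sigma|=j}\ \sum_{z\in I_\sigma}\delta h(\sigma,z).
\]
Then $A_0=h_{W_\nu}(v)$, and all terms of $H_j$ are nonnegative.

\subsection{The recursion}

\begin{lem}\label{lem:recursion}
The identity \eqref{eqn:master} holds.
\end{lem}

\begin{proof}
For $1\leq j\leq k$, apply Lemma \ref{lem:cancel} with
$\Phi(x,y,I)=\sum_{z\in I}h_{(z,x,y)}(v)$ if $|I|\leq j$, and $\Phi=0$
otherwise. A triangle with $|I_\sigma|<j$ contributes $3h_\sigma(v)$. One
with $|I_\sigma|=j$ contributes
$-\sum_{z\in I_\sigma}(h_\sigma(v)+\delta h(\sigma,z))$. Hence
\[ H_j=3(A_0+\dots+A_{j-1})-jA_j. \]
With $G_j=A_0+\dots+A_j$, this reads $H_j=(j+3)G_{j-1}-jG_j$, or
\[
\frac{H_j}{j\binom{j+3}3}=\frac{G_{j-1}}{\binom{j+2}3}
-\frac{G_j}{\binom{j+3}3}.
\]
Summing over $j$ gives \eqref{eqn:master}.
\end{proof}

\subsection{The remainder}
The next estimate is where we need $v$ to be invariant rather than only
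automorphic.

\begin{lem}\label{lem:linear}
There is a constant $C$, depending only on $Z$, $W$ and $v$, such that
$|A_j|\leq C(j+2)$ for all $j\leq k$ and all large $\nu$.
\end{lem}

\begin{proof}
We first write $h_\sigma(v)$ as a sum of terms that depend only on one
edge and on the disk. Substituting \eqref{eqn:weights} in the definition
of $h_\sigma$ gives
\begin{equation}\label{eqn:expand}
h_\sigma(v)=\sum_{\mathrm{cyc}}
\bigl([p_x(y),p_y(x)]+[p_x(u),p_x(y)]+[s_y,s_x]\bigr),
\end{equation}
where $s_x=p_x(u)-p_x(y)$ and $s_y=p_y(u)-p_y(x)$. A direct calculation
shows that the product
\begin{equation}\label{eqn:product}
\mu_{xy}:=-s_xs_y=\frac{v(x)v(y)}{(x-y)^2}
\end{equation}
is symmetric in $x,y$ and independent of $u$.

Choose a nonzero tangent vector $t_x$ at each $x\in W_\nu$, equivariantly,
with $t_x=v(x)$ whenever $v(x)\neq0$. If $x\in\partial D$, let
$\tau_x=\tau_x(D)$ be the unit complex number for which $t_x/\tau_x$ is
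positively tangent to $\partial D$. In a coordinate where $\partial D$ is
the real axis, one sees that the values of $p_x$ on
$\partial D\setminus\{x\}$ differ by real multiples of $\tau_x$. If
$|\tau|=1$ and $\alpha-\beta\in\tau\R$, then
$[\alpha,\beta]=\frac12\im((\alpha^2-\beta^2)\bar\tau^2)$. We apply this to
the middle term of \eqref{eqn:expand}. For the last term we use
$s_x\in\tau_x\R$, $s_y\in\tau_y\R$ and \eqref{eqn:product}. After
regrouping we obtain $h_\sigma(v)=\sum_{\mathrm{cyc}}\psi(x,y,D_\sigma)$,
where
\begin{align*}
\psi(x,y,D)={}&[p_x(y),p_y(x)]
+\tfrac12\im\bigl(p_y(x)^2\bar\tau_y^2-p_x(y)^2\bar\tau_x^2\bigr)\\
&+\re(\mu_{xy}\bar\tau_x\bar\tau_y)\,[\tau_x,\tau_y].
\end{align*}
This function is antisymmetric in $x,y$.

Next we bound its coefficients. Choose pairwise disjoint round disks about
the points of $W$, invariantly under $\Gamma$. For large $\nu$, each
$x\in W_\nu$ lies in one of them, $O_x$, at a definite distance from its
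boundary. As $v$ is invariant and $W/\Gamma$ is finite, we have
$|p_x|\leq C_0$ on $\CP^1\setminus\dev(O_x)$ for a constant $C_0$
depending only on $Z,W,v$. If $x,y\in\partial D$, then Lemma
\ref{lem:disks}(i) shows that this bound holds on $D\setminus O_x$. In
particular $|p_x(y)|\leq C_0$. The connected set $\partial D$ contains a
point $u$ outside $O_x\cup O_y$, and using it in \eqref{eqn:product} gives
$|\mu_{xy}|\leq4C_0^2$. Along the pencil of $x,y$ the numbers
$\tau_x,\tau_y$ rotate at unit speed, so
\[ |\partial_\phi\psi(x,y,D_\phi)|\leq C_1 \]
with $C_1$ depending only on $C_0$.

Let $J(x,y)$ be the set of parameters in this pencil with
$|I(D_\phi)|\leq j$. It is a finite union of closed arcs. Their final
points are the triangles $(x,y,u)$ with $j$ interior points, and their
initial points are the triangles $(y,x,u)$ with $j$ interior points.
Therefore
\[
A_j=\avg_{\{x,y\}}\int_{J(x,y)}\partial_\phi\psi(x,y,D_\phi)\,d\phi,
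\qquad
|A_j|\leq\frac{C_1}2\avg_x\ \sum_y|J(x,y)|.
\]
Finally, fix $x$ and regard each $J(x,y)$ as a set of inward normals at
$x$. The disks with a given normal are nested, and one with at most $j$
interior points contains at most $j+2$ points of $W_\nu$ other than $x$.
So each direction lies in $J(x,y)$ for at most $j+2$ points $y$, and
$\sum_y|J(x,y)|\leq2\pi(j+2)$. We can take $C=\pi C_1|W/\Gamma|$.
\end{proof}

\begin{prop}\label{prop:lower}
We have $h_W(v)\geq0$. If $\sigma$ is a triangle of $W$, if
$z\in I_\sigma$, and if $m=|W\cap D_\sigma|$, then
\[ h_W(v)\geq\frac{\delta h(\sigma,z)}{m\binom{m+3}3}. \]
\end{prop}

\begin{proof}
By Lemma \ref{lem:linear}, the last term in \eqref{eqn:master} has
absolute value at most $C'/k$, where $C'$ is independent of $k$ and $\nu$.
Let $\nu\to\infty$ using Lemma \ref{lem:continuity}, and then let
$k\to\infty$. This proves the first assertion. For the second, take
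$k\geq m$. The $\Gamma$-orbit of $(\sigma,z)$ consists of
$[\Gamma:\Gamma']$ orbits of $\Gamma'$. For large $\nu$, each of them is
displaced to a triangle of $W_\nu$ with at most $m$ interior points,
together with one of those points. Keep only the corresponding terms of
$H_1,\dots,H_m$ in \eqref{eqn:master}, and take the same limits.
\end{proof}

\subsection{The case of equality}

\begin{proof}[Proof of Theorem \ref{thm:moving}]
It remains to consider the case $h_W(v)=0$. Call a round disk $D$
\emph{rigid} if $v$ agrees with one M\"obius field on $W\cap D$. We claim
that $D$ is rigid whenever $|W\cap\partial D|\geq3$.

Suppose first that $D$ is not empty. By Proposition \ref{prop:lower} and
Lemma \ref{lem:tetrahedron}, the field $v$ is M\"obius on any three
boundary points together with any interior point. As three values
determine a M\"obius field, $D$ is rigid. If $D$ is empty, choose two
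consecutive points of $W\cap\partial D$ and turn $D$ in their pencil so
that the other boundary points enter the disk. Until a new point reaches
the boundary, the set of interior points stays the same and the diameters
stay bounded. The pencil contains no antipodal pair, so a new point
reaches the boundary after an angle less than $\pi$. The resulting disk is
rigid by the first case, and it contains $W\cap D$. This proves the claim.

Fix $x\in W$ and a direction $\phi$ at $x$. By Lemma \ref{lem:disks}, the
nested family of round disks with inward normal $\phi$ at $x$ has
unbounded diameters. By Lemma \ref{lem:diameter}, it has a smallest member
$D(\phi)$ containing at least three points of $W$. This is the only member
with at least three points of $W$ of which at most one is interior. It is
rigid, because either it contains exactly three points or the claim
applies. Let $M(\phi)$ be its M\"obius field.

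If $\phi_i\to\phi$, then any limit of the disks $D(\phi_i)$ has the
property characterizing $D(\phi)$. So for large $i$ we have
$W\cap D(\phi_i)\subset D(\phi)$, and hence $M(\phi_i)=M(\phi)$. Thus
$M(\phi)$ is a field $M_x$ independent of $\phi$.

If $x,y$ lie on the boundary of an empty disk, then turning it in their
pencil produces a cell containing both, and so $M_x=M_y$. These pairs
connect $W$. Indeed, let $D$ be a round disk with $x,y\in\partial D$ and
$z\in I(D)$. Shrinking $D$ toward $x$ and toward $y$ joins $x$ to $z$ and
$z$ to $y$ by disks with fewer interior points. By induction $M_x$ is
constant on the points of $W$ in any round disk, since any two of them lie
on the boundary of a round subdisk. Moreover, every small disk can be
enlarged to one containing a point of $W$. Two round disks that contain
points of $W$ and whose interiors meet give the same field. This is clear
if they are nested. If they cross, pass from one to the other through the
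intermediate disks of their pencil, enlarging each empty one about a fixed
common interior point until it meets $W$. This gives a continuous family of
round disks meeting $W$, along which the field is locally constant. As
$\tZ$ is connected, $M_x$ is one field $M$ for all $x$.

Now $v=M$ on $W$, and $W$ contains three points with distinct developed
images. Invariance of $v$ therefore implies invariance of $M$. So $M$
descends to a holomorphic vector field on a closed surface of genus at
least two, and $M=0$.
\end{proof}

\section{Positivity: Holomorphic vector fields}\label{sec:holomorphic}

We now prove Theorem \ref{thm:positivity}(ii), again for all nets:

\begin{thm}\label{thm:holomorphic}
Let $U$ be a $\Gamma$-invariant net and let $w_1,w_2$ be holomorphic
automorphic vector fields. Then $\omega_U(w_1,w_2)=0$, and $h_U(w_1)<0$
unless $w_1$ is a M\"obius field.
\end{thm}

\subsection{Refinement}

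\begin{prop}\label{prop:refine}
Let $U\subset W$ be $\Gamma$-invariant nets and let $v,w$ be automorphic.
Then $\omega_W(v,w)=\omega_U(v,w)$ and $h_W(v)\geq h_U(v)$. The inequality
is strict if some cell $D$ of $U$ has an interior point $z\in W$ with
$\delta h(\sigma,z)>0$ for all positively ordered triples $\sigma$ in
$U\cap\partial D$.
\end{prop}

\begin{proof}
Let $R$ bound the diameters of the empty disks of $U$. Choose $W_\nu\to W$
generic at scale $R+1$, and let $U_\nu\subset W_\nu$ correspond to $U$. Let
$c$ be either $h_\bullet(v)$ or $\omega_\bullet(v,w)$. For $0\leq t\leq1$
put
\[ F(t)=\avg_\sigma(1-t)^{b}\,t^{j}\,c(\sigma). \]
Here $\sigma$ runs over the triangles of $W_\nu$ with
$I_\sigma\cap U_\nu=\emptyset$, the exponent $b$ is the number of vertices
of $\sigma$ outside $U_\nu$, and $j=|I_\sigma|$. The sum is finite. The
value $F(0)$ is the sum of $c$ over the cells of $W_\nu$, and $F(1)$ is its
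sum over the cells of $U_\nu$.

Fix $0<t<1$. Let $r(x)=1$ for $x\in U_\nu$ and $r(x)=1-t$ otherwise. Apply
Lemma \ref{lem:cancel} to
\[ \Phi(x,y,I)=r(x)r(y)\,t^{|I|-1}\sum_{z\in I}c(z,x,y) \]
if $I\cap U_\nu=\emptyset$, and $\Phi=0$ otherwise. For a triangle as
above, the difference $\Phi(x,y,I_\sigma\cup\{u\})-\Phi(x,y,I_\sigma)$
equals
\[ -(1-t)^bt^{j-1}\sum_{z\in I_\sigma}c(z,x,y), \]
plus the term $(1-t)^{b-1}t^jc(\sigma)$ if $u\notin U_\nu$. The conclusion
of the lemma can thus be written as
\[
F'(t)=-\avg_\sigma(1-t)^bt^{j-1}\sum_{z\in I_\sigma}\delta c(\sigma,z).
\]
Integrate, apply Lemma \ref{lem:tetrahedron}, and let $\nu\to\infty$. This
gives the equality and the inequality.

For strictness, Lemma \ref{lem:continuity} shows that each translate of
$D$ gives rise to at least one cell of $U_\nu$. This is a triangle with
$b=0$ and $1\leq j\leq|W\cap D|$, whose disk contains the displaced
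translate of $z$. Its weight after integration is $1/j$. Hence
$h_W(v)-h_U(v)\geq\min_\sigma\delta h(\sigma,z)/|W\cap D|$.
\end{proof}

\subsection{Fine nets}

\begin{proof}[Proof of Theorem \ref{thm:holomorphic}]
For small $\epsilon$, extend $U/\Gamma$ to a maximal $\epsilon$-separated
subset of $Z$, and let $W^\epsilon$ be its preimage in $\tZ$. Cover $Z$ by
finitely many bilipschitz projective charts. For small $r$, a round disk
of diameter $r$ is a Euclidean disk in one of these charts, so it contains
a metric ball of radius comparable to $r$. Every larger round disk
contains one of diameter $r$. Since $W^\epsilon$ is $\epsilon$-dense, its
empty disks have diameter $O(\epsilon)$. The sums defining
$h_{W^\epsilon}$ and $\omega_{W^\epsilon}$ therefore have
$O(\epsilon^{-2})$ terms.

For a holomorphic field $w$, Taylor's formula gives
\[ a^w_{xy}=\frac{w(x)-w(y)}{x-y}-\frac{w'(x)+w'(y)}2=O(|x-y|^2). \]
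Each term is thus $O(\epsilon^4)$, and both sums tend to zero. Proposition
\ref{prop:refine} now gives $\omega_U(w_1,w_2)=0$ and $h_U(w_1)\leq0$.

Suppose that $w_1$ is not a M\"obius field. Then it agrees with any given
M\"obius field only on a discrete set. Take a cell $D$ of $U$; one is found
by enlarging a disk through a point of $U$ until it meets a second point,
and then turning it in their pencil. Choose an interior point $z$ of $D$ at
which $w_1$ differs from each of the finitely many M\"obius fields
interpolating it at three points of $U\cap\partial D$. By Lemma
\ref{lem:tetrahedron} and Proposition \ref{prop:refine},
\[ h_U(w_1)<h_{U\cup\Gamma z}(w_1)\leq0. \qedhere \]
\end{proof}

\section{The K\"ahler structure of $P(\Theta)$}\label{sec:kahler}

Fix $X\in P(\Theta)$, with projective structure $Z$. Let
$\mathcal X\subset\Sh$ be the complex analytic set of those $s$ for which
$\exp(s+i\Theta)$ satisfies \eqref{eqn:vertex}. The product equations hold
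on all of $\Sh$, so $\mathcal X$ is cut out by $n$ holomorphic equations,
and $P(\Theta)=\mathcal X\cap\Sh_\R$. Define
\[ K=\{q_v: v\text{ is an invariant vector field}\}\subset\Sh. \]
By Theorem \ref{thm:positivity}(i), the space $K$ has complex dimension
$n$, and $h$ is positive definite on it. Orthogonal complements below are
taken with respect to $\omega$.

\subsection{Nondegeneracy}

\begin{lem}\label{lem:tangent}
The common kernel of the differentials at $X$ of the equations of
$\mathcal X$ is $K^\perp$, and $K\subset K^\perp$.
\end{lem}

\begin{proof}
Place a vertex $x$ at $\infty$, as in \eqref{eqn:vertex}, so that
$X_1\cdots X_j$ is a fixed nonzero multiple of $y_{j+1}-y_j$. Up to this
multiple, the derivative of the second equation in the direction
$q\in\Sh$ is
\[ \sum_j(y_{j+1}-y_j)(q_1+\dots+q_j)=-\sum_jq_jy_j, \]
since $\sum_jq_j=0$. On the other hand, \eqref{eqn:pairing} and
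\eqref{eqn:weights} give
\[ \omega(q,q_v)=-\frac12\sum_{x\in V}\sum_jq_j\,p_x(y_j). \]
With $x=\infty$ the function $p_x$ is affine, and its slope can be
prescribed independently at each vertex by the choice of $v$. This proves
the first assertion. The second holds because moving the vertices on $Z$
produces solutions of \eqref{eqn:vertex}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
The spaces $K$ and $\bar K$ are isotropic, and $\omega$ pairs them
nondegenerately because $h$ is definite on $K$. So their sum is direct and
is a symplectic subspace of dimension $2n$. Its complement
\[ T_\C=(K\oplus\bar K)^\perp \]
is symplectic of dimension $6g-6$. It is invariant under conjugation, and
its set of real points is $T=K^\perp\cap\Sh_\R$. Hence $\omega$ is
nondegenerate on $T$, and $T$ has codimension $2n$ in $\Sh_\R$. By Lemma
\ref{lem:tangent}, the $2n$ real equations of $P(\Theta)$ have independent
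differentials at $X$, with common kernel $T$. The implicit function
theorem completes the proof.
\end{proof}

We also obtain the decomposition
\begin{equation}\label{eqn:split}
K^\perp=K\oplus T_\C,
\end{equation}
whose summands are orthogonal for both $\omega$ and $h$.

\subsection{The complex structure}
By Lemma \ref{lem:tangent}, the set $\mathcal X$ is smooth near $X$, of
dimension $6g-6+n$. The pairs $(Z',V')$ near $(Z,V)$, consisting of a
marked projective structure and $n$ labeled points, form a complex
manifold of the same dimension. Taking cross ratios maps it
holomorphically to $\mathcal X$. Cross ratios determine the holonomy and
the developed vertices, so this map is locally injective by Section
\ref{sec:projective}. It is therefore a local biholomorphism.

On $P(\Theta)$ its inverse is the construction of Section
\ref{sec:pattern}. Indeed, if $(Z',V')$ has cross ratios in $P(\Theta)$,
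then by Lemma \ref{lem:disks}(ii) their polygons and lunes lift to
$\tZ'$ near the original ones. This gives a projective map from the glued
surface to $Z'$ that respects the markings, and such a map is an
isomorphism. Consequently $\conf$ and the holonomy map $\hol$ extend to
holomorphic submersions of $\mathcal X$ near $X$, with $\ker d\hol=K$.

If $\dev_t$ is a family of developing maps on a fixed Riemann surface, its
velocity pulls back to a holomorphic automorphic field $w$, and the
Schwarzian derivative varies by $w'''$. Conversely, for any holomorphic
automorphic $w$ the expression $w'''$ is a quadratic differential on $Z$,
so $w$ arises in this way modulo a M\"obius field. Thus
\begin{equation}\label{eqn:kernel}
\ker d\conf=K+\{q_w:w\text{ is holomorphic and automorphic}\}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
Let $N=T_\C\cap\ker d\conf$, so that $\ker d\conf=K\oplus N$. Given
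$\eta\in N$, use \eqref{eqn:kernel} to write $q_w=\kappa+\eta$ with
$\kappa\in K$ and $w$ holomorphic. If $\eta\neq0$, then $w$ is not a
M\"obius field, and Theorem \ref{thm:positivity} gives
\[ h(\eta)=h(q_w)-h(\kappa)<0. \]
In the same way $\omega(\eta_1,\eta_2)=\omega(q_{w_1},q_{w_2})=0$ for
$\eta_1,\eta_2\in N$.

Since $h$ vanishes on real vectors, $N\cap T=0$. So $d\conf$ is injective
on $T$, and it is an isomorphism by dimension. Let $J$ be the induced
complex structure on $T$. For $\xi\in T$ we have $\xi+iJ\xi\in N$. Taking
the real part of $\omega(\xi_1+iJ\xi_1,\xi_2+iJ\xi_2)=0$ shows that $J$
preserves $\omega$. If $\xi\neq0$, then
\[ \omega(\xi,J\xi)=-\tfrac12\,h(\xi+iJ\xi)>0. \]
The form $\omega$ is closed because it has constant coefficients on $\Sh$.
It is therefore a K\"ahler form.
\end{proof}

\subsection{Application: Holonomy, refinement, and fixed metrics}

\begin{cor}\label{cor:real}
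The holonomy map is a totally real immersion of $P(\Theta)$, of maximal
dimension, in the character variety. In particular, the image of a
nonempty open subset of $P(\Theta)$ is Zariski dense in an irreducible
component of that variety.
\end{cor}

\begin{proof}
By \eqref{eqn:split}, the map $d\hol$ restricts to a complex linear
isomorphism on $T_\C=T\oplus iT$. A holomorphic function vanishing on a
totally real submanifold of maximal dimension vanishes near it.
\end{proof}

Each pattern on $Z$ now gives a norm on the tangent space of $\T(S)$ at
the conformal structure of $Z$, namely
$\|d\conf(\xi)\|^2=\omega(\xi,J\xi)$. Given a tangent vector $\beta$,
choose a smooth family of projective structures through $Z$ inducing it,
and let $v_\beta$ be the automorphic field given by the velocity of its
developing maps.

\begin{cor}\label{cor:minimax}
We have
\[ \|\beta\|^2=2\max_w\min_v\,h_{\tV}(v_\beta+w+v), \]
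where $w$ runs over holomorphic automorphic fields and $v$ over invariant
fields. Consequently, if two patterns on $Z$ have vertex sets
$V\subset V'$, then the norm defined by the first is at most the norm
defined by the second.
\end{cor}

\begin{proof}
Write $\beta=d\conf(\xi)$ with $\xi\in T$, and put
$\xi'=\frac12(\xi-iJ\xi)$. Then $d\conf(\xi')=\beta$ and
$h(\xi')=\frac12\|\beta\|^2$. The spaces $K$, $N$ and $\bar N$ are pairwise
$h$-orthogonal, and $\xi'\in\bar N$. Thus
$q_{v_\beta+w+v}=\xi'+\eta+\kappa$ has value $h(\xi')+h(\eta)+h(\kappa)$.
Here $\eta\in N$ is determined by $w$ and takes all values in $N$, and for
each $w$ the vector $\kappa$ takes all values in $K$. The formula follows
from the signs of $h$ on $K$ and $N$. The comparison then follows from
Proposition \ref{prop:refine}.
\end{proof}

\begin{cor}\label{cor:dual}
Suppose that all angles of $X$ are positive. Near $X$, the circle patterns
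with the same induced hyperbolic metric as $X$ form a real-analytic
manifold of dimension $6g-6$. On it, $\conf$ is a local diffeomorphism and
$-\omega$ is a K\"ahler form.
\end{cor}

\begin{proof}
These patterns form the set $\mathcal X\cap(\log|X|+i\Sh_\R)$. The
arguments of nearby cross ratios satisfy the conditions of Section
\ref{sec:crossratios}, so the preceding results apply at each point. The
kernel of the linearized equations is $K^\perp\cap i\Sh_\R=iT$.
Multiplication by $i$ commutes with $d\conf$ and changes the sign of
$\omega$, so the assertions follow from those for $T$.
\end{proof}

\end{document}
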